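\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of entire minimal graphs]
{Uniqueness of the Bombieri--De Giorgi--Giusti entire minimal graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to rigid motions and dilations, only one entire minimal graph
in $\R^{2m+1}$, $2m\geq 8$, has the cylinder over the Simons cone as a tangent cone
at infinity. It is the graph found by Bombieri, De Giorgi, and Giusti in 1969.
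No symmetry or growth condition is assumed. The same uniqueness holds for every
area-minimizing quadratic cone. As a consequence, we classify all entire solutions
of the minimal surface equation that are invariant under $O(p)\times O(q)$.

The proof combines asymptotics at infinity with a maximum principle for the
linearized operator in a narrow region around the singular axis of the cylinder.
\end{abstract}

\maketitle

\section{Introduction}

We study solutions of the minimal surface equation in the whole space,
\begin{equation}\label{mse}
\operatorname{div}\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)=0
\quad\text{in }\R^n .
\end{equation}
Points of $\R^{n+1}$ are written $X=(x,y)$, with $x\in\R^n$, and we set $r=|x|$.
We call $\Sigma$ the graph of $u$ and $E=\{y<u(x)\}$ its subgraph, which minimizes
perimeter. A {\it blow-down} of $u$ is a limit in $L^1_{\rm loc}$ of $E/R_k$ for some
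$R_k\to\infty$. If $u$ is not affine, every blow-down is a vertical cylinder
$F\times\R$, where $F$ is a nontrivial minimizing cone other than a half-space.
This forces $n\geq 8$; see \cite{DG} and Chapter~17 of \cite{G}.

Let $n=p+q$ with $p,q\geq2$, and for $x=(x^1,x^2)\in\R^p\times\R^q$ let
$$
s=|x^1|,\qquad t=|x^2|.
$$
A function of $s$ and $t$ alone is said to be {\it doubly radial}. The quadratic cones are
$$
\cC=\{(q-1)s^2=(p-1)t^2\}=\partial\cO,\qquad \cO=\{(q-1)s^2>(p-1)t^2\},
$$
and $p=q$ gives the Simons cone. The cone $\cC$ is minimizing if and only if
\begin{equation}\label{range}
n\geq 9,\qquad\text{or}\qquad n=8\ \text{ and }\ p,q\geq 3;
\end{equation}
see \cite{BDG,La,Sm}. Each of these cones arises at infinity from an entire graph.

\begin{theorem}[\textbf{Bombieri--De Giorgi--Giusti \cite{BDG} for $p=q$, Simon \cite{S89}}]
\label{exist}
If \eqref{range} holds, then \eqref{mse} has a solution with blow-down $\cO\times\R$.
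\end{theorem}

The solution of \cite{BDG} is doubly radial, odd with respect to the Simons cone,
and positive in $\cO$. It is the counterexample to the Bernstein problem, and it
underlies the counterexample to De Giorgi's conjecture \cite{dPKW} and the fractional
minimal graphs of \cite{dPW}. It is obtained as a limit of Dirichlet problems between two
barriers, and this leaves open whether it is unique. We are not aware of an earlier
answer, even among doubly radial solutions. Our main result gives one with no
symmetry assumption.

\begin{theorem}\label{main}
Assume \eqref{range}. Let $u$ and $v$ be solutions of \eqref{mse}, each having
$\cO\times\R$ as a blow-down. Then there exist $\lambda>0$, $x_0\in\R^n$, and $c\in\R$
such that
$$
u(x)=\lambda^{-1}v\big(\lambda(x-x_0)\big)+c\qquad\text{for all }x\in\R^n.
$$
\end{theorem}

Changing the sign of $u$ interchanges the two sides of $\cC$. Thus all entire minimal graphs
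with tangent cone $\cC\times\R$ at infinity agree up to a rigid motion and a dilation.
For symmetric solutions no hypothesis at infinity is needed.

\begin{corollary}\label{cor}
Nonconstant doubly radial solutions of \eqref{mse} exist if and only if \eqref{range} holds.
If $U$ is one of them, then all of them are of the form $\pm\lambda^{-1}U(\lambda x)+c$.
\end{corollary}

Rigidity results of this kind were known for the cone itself. Simon and Solomon \cite{SS}
and Mazet \cite{M} classified the minimal hypersurfaces asymptotic to quadratic cones,
and Lee and Sarnataro \cite{LS} have recently proved a uniqueness theorem for Allen--Cahn
minimizers asymptotic to the Simons cone. The cylinder $\cC\times\R$ is harder to treat,
since its singular axis $\{r=0\}$ reaches infinity. For entire graphs, Simon \cite{S89}
proved uniqueness of the tangent cylinder and estimates on the growth of the gradient.
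Simon \cite{S21} and Edelen and Sz\'ekelyhidi \cite{ES} classified the minimal
hypersurfaces lying on one side of the cylinder. An entire graph with this tangent cone
does not lie on one side, but the theorem of \cite{ES} is an essential tool below.

Our proof shares some features with the scheme by which Cabr\'e \cite{C} proved uniqueness of the saddle-shaped
solution of the Allen--Cahn equation. There, asymptotics at infinity are combined with a
maximum principle for the linearized operator. That principle is obtained by separating
a narrow region, where the natural positive supersolution degenerates, from the rest
of the domain, and it is then applied also to derivatives of the solution.

Here the linearized operator is the Jacobi operator $J=\Delta_\Sigma+|A|^2$. We call
solutions of $J\psi=0$ Jacobi fields. A positive one is the last component of the
upward unit normal $\nu$,
$$
\varphi=(1+|\nabla u|^2)^{-1/2}.
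$$
The narrow region is a thin tube around the axis. Let $\gamma<\gamma'$ be the roots of
$$
\mu^2-(n-3)\mu+(n-2)=0 .
$$
For $n\geq8$ we have $1<\gamma\leq2$, $\gamma'\geq\gamma+1$, and $\gamma+\gamma'=n-3$.
The powers $r^{-\beta}$ with $\gamma<\beta<\gamma'$ are strict supersolutions on
$\cC\times\R$. They resemble the weights $s^{-b}$ and $t^{-b}$ in \cite{C}. We fix
$$
\beta=\gamma+\tfrac12,\qquad
\cA_R=\Sigma\cap\{R\leq|X|\leq 2R\},\qquad
N_\psi(R)=\sup_{\cA_R}\,(r/R)^\beta|\psi| .
$$
The next result says that weighted maxima are not achieved in the tube.

\begin{proposition}\label{mp}
Let $u$ be as in Theorem~\ref{main}. For every $\ep>0$ there exist $\delta>0$ and $R_0$
such that, for all $R\geq R_0$ and every Jacobi field $\psi$ on $\Sigma$,
$$
(r/R)^\beta|\psi|\leq \ep\max\{N_\psi(R/2),N_\psi(R),N_\psi(2R)\}
\quad\text{in }\cA_R\cap\{r\leq\delta R\}.
$$
\end{proposition}

Related non-concentration estimates appear in \cite{Sz,ES}. We apply
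Proposition~\ref{mp} first to $\varphi$ and then to the derivatives of $u$ along rotations.
This gives the following.

\begin{proposition}\label{sym}
Let $u$ be as in Theorem~\ref{main}. Then $u$ is doubly radial after a translation of $\R^n$.
\end{proposition}

Once two solutions are doubly radial, we compare them in the $(s,t)$ quadrant.
Their asymptotics show that the difference changes sign only once along a large curve.
The maximum principle then makes the difference monotone along the $s$-axis, and a
suitable dilation makes it constant.

The cones with $(p,q)=(4,4)$ and $(3,5)$ are, up to congruence, the only known singular
minimizing cones in $\R^8$. If there are no others, Theorem~\ref{main} shows that
$\R^9$ contains exactly two non-flat entire minimal graphs, up to rigid motions and
dilations. In higher dimensions we leave the following problem open.

\medskip
\noindent\textbf{Open Question 1.6.}
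Does Theorem~\ref{main} hold for the other minimizing isoparametric cones
considered in \cite{S89}?
\medskip

Section~2 contains the proof of Proposition~\ref{mp}, and in section~3 we use it to find
the behavior of $\varphi$ at infinity. Section~4 is devoted to Proposition~\ref{sym}.
In section~5 we obtain the asymptotics of doubly radial solutions, and in section~6 we
prove Theorem~\ref{main} and Corollary~\ref{cor}.

\section{The maximum principle near the axis}

In sections 2 to 5 we assume \eqref{range}, and $u$ is a solution with blow-down
$\cO\times\R$. Constants may depend on $u$. We use freely that minimizing sets are compact
in $L^1_{\rm loc}$, and that their boundaries then converge locally in Hausdorff distance,
and smoothly near regular points of the limit; see \cite{G}.

Let $G=SO(p)\times SO(q)$. Define $\theta_0\in(0,\pi/2)$ by
$\tan^2\theta_0=(q-1)/(p-1)$, and let
$$
\xi=s\cos\theta_0+t\sin\theta_0,\qquad z=s\sin\theta_0-t\cos\theta_0 ,
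$$
so that $\cC=\{z=0\}$ and $\cO=\{z>0\}$. We need three known results.

\smallskip
(A) (Hardt--Simon \cite{HS}; see also \cite{Li}.) The cone $\cC$ is strictly minimizing and
strictly stable. The sets $\{\pm z>0\}$ are foliated by the dilations of two smooth,
connected, $G$-invariant minimizing hypersurfaces $\cL_\pm$, which are transversal to the
rays from the origin. At infinity, $\cL_\pm$ is given by $z=\pm\xi^{-\gamma}(1+o(1))$, and this
expansion may be differentiated. We call these dilations the {\it leaves}. Every minimizing
boundary contained in $\{z\geq0\}$ or in $\{z\leq 0\}$ is $\cC$ or a leaf.

\smallskip
(B) (Edelen--Sz\'ekelyhidi \cite{ES}.) A complete embedded minimal hypersurface lying on one
side of $\cC\times\R$, whose density at infinity is less than twice that of $\cC\times\R$,
equals $\cL\times\R$ for some leaf $\cL$.

\smallskip
(C) (Bombieri--Giusti \cite{BG}.) If $f>0$ is superharmonic on an entire minimal graph,
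then in any ball centered on the graph the mean of $f$ is at most $C(n)\inf f$.

\smallskip
The link $\Lambda=\cC\cap\{r=1\}$ is a product of two spheres, and $-\Delta_\Lambda$ has eigenvalues
$$
(n-2)\Big\{\frac{j(j+p-2)}{p-1}+\frac{k(k+q-2)}{q-1}\Big\},\qquad j,k\geq0 .
$$
The Jacobi operator of $\cC$ is
$\partial_r^2+(n-2)r^{-1}\partial_r+r^{-2}(\Delta_\Lambda+n-2)$. Hence its homogeneous
Jacobi fields have degrees $-\gamma$ and $-\gamma'$ (the $G$-invariant ones), $0$ and $3-n$,
$1$ and $2-n$, and then a discrete set of degrees outside $[2-n,1]$. Those of degrees $0$
and $1$ span the space $\cK$ of fields generated by rigid motions.

By the monotonicity formula, the area ratios of $\Sigma$ in all balls are at most the density of
$\cC\times\R$. Covering by balls of radius $\rho$, we get
\begin{equation}\label{area}
\mathcal H^n\big(\Sigma\cap\{r\leq\rho,\ |y|\leq R\}\big)\leq C\rho^{n-1}R
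\qquad\text{for }0<\rho\leq R.
\end{equation}

Every blow-down of $u$ is a horizontal rotation of $\cO\times\R$. Indeed, the blow-downs form a
compact connected family of vertical cylinders. If one of them is close to a rotation of
$\cO\times\R$, then the link of its cross-section is a small minimal graph over the
corresponding rotation of $\Lambda$. All Jacobi fields of $\Lambda$ in the sphere come from
rotations, so by the implicit function theorem this link is itself a rotation of $\Lambda$.
The rotations of $\cO\times\R$ thus form an open and closed part of the family.

Whenever we pass to a limit in what follows, we take a subsequence and rotate $\R^n$ so that
the blow-down is $\cO\times\R$. The next lemma describes $\Sigma$ at the scale $r$.

\begin{lemma}\label{blowup}
Let $X_k=(x_k,y_k)\in\Sigma$ with $|X_k|\to\infty$, and let $r_k=|x_k|$. Then $r_k\to\infty$,
and a subsequence of $(\Sigma-(0,y_k))/r_k$ converges smoothly in $\{r>0\}$ to $\cL\times\R$,
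where $\cL$ is $\cC$ or a leaf. The limit of the subgraphs is the side of $\cL\times\R$
which contains the far part of $\{t=0\}$.
\end{lemma}

\begin{proof}
Since $u$ is locally bounded, $r_k\to\infty$. We may assume that $E/r_k\to\cO\times\R$, and hence
that $\{u>0\}/r_k\to\cO$. If $y_k/r_k$ is bounded, there is nothing more to prove.

Suppose that $y_k/r_k\to+\infty$; the other sign is treated in the same way with complements.
Let $F$ be a limit of $(E-(0,y_k))/r_k$. Its boundary contains a point with $r=1$. The slices
$\{u>y\}$ of $E$ decrease in $y$, and therefore $F\subset\cO\times\R$.

We apply (C) to $\varphi$ on the rescaled graphs. If the infimum of $\varphi$ in some ball tends
to zero along a subsequence, then $\varphi\to0$ in $L^1_{\rm loc}$. In this case $F$ is a vertical
cylinder, and (A) gives the conclusion. Otherwise $\varphi$ is locally bounded below, so
$\partial F$ is locally a Lipschitz graph in the $y$ direction, and thus smooth. Its density at
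infinity is at most that of $\cC\times\R$. By (B) it is vertical, a contradiction.
\end{proof}

It follows that $\varphi\to0$ at infinity. It also follows that Schauder estimates and the Harnack
inequality for $J$ hold with uniform constants in intrinsic balls of radius $r/2$, outside a
compact subset of $\Sigma$. In particular,
\begin{equation}\label{gradphi}
|\nabla_\Sigma\varphi|\leq C\varphi/r\qquad\text{for $|X|$ large.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{mp}]
If the statement fails, there are $R_k\to\infty$, Jacobi fields $\psi_k$ for which the maximum on
the right hand side equals $1$, and points $X_k\in\cA_{R_k}$ such that
$$
r_k/R_k\to0\qquad\text{and}\qquad (r_k/R_k)^\beta|\psi_k(X_k)|\geq\ep .
$$
The functions $(r_k/R_k)^\beta\psi_k((0,y_k)+r_kX)$ are bounded by $2^\beta r^{-\beta}$ in larger and
larger balls. By Lemma~\ref{blowup}, a subsequence converges to a Jacobi field $\psi\not\equiv0$ on
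$(\cL\setminus\{0\})\times\R$ with $|\psi|\leq 2^\beta r^{-\beta}$.

We compare $\psi$ with a positive Jacobi field $\zeta$ independent of $y$. If $\cL=\cC$, take
$\zeta=r^{-\gamma}+r^{-\gamma'}$. If $\cL$ is a leaf, take $\zeta=|x\cdot\nu_{\cL}|$, which is
comparable to $r^{-\gamma}$ by (A). Since $\gamma<\beta<\gamma'$, the quotient $\psi/\zeta$ tends to
zero uniformly in $y$ as $r\to\infty$ and, in the case of the cone, as $r\to0$. Translating in $y$
and passing to a limit, we may assume that $|\psi|/\zeta$ achieves its positive supremum. The strong
maximum principle makes $\psi/\zeta$ a nonzero constant, which contradicts its decay.
\end{proof}

We will also need a Liouville theorem on the cylinder.

\begin{lemma}\label{liouville}
Let $\psi$ be a Jacobi field on $(\cC\setminus\{0\})\times\R$ with zero mean on each orbit of $G$.
Suppose that
$$
|\psi|\leq C(|X|/r)^\beta\big(|X|^{\mu_1}+|X|^{\mu_2}\big)
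$$
for some $\mu_1,\mu_2\in(2-n,0)$. Then $\psi\equiv0$.
\end{lemma}

\begin{proof}
Let $f(r,y)=\|\psi(r\,\cdot,y)\|_{L^2(\Lambda)}$. The first nonzero eigenvalue of $\Lambda$ is $n-2$, and so
$f_{rr}+(n-2)f_r/r+f_{yy}\geq0$ in the weak sense. That is, $f$ defines a subharmonic function
in $\R^{n-1}\times\R$ off the axis. Since $\beta<n-3$, the axis is removable away from the origin.
The mean value inequality in balls of radius $|X|/2$ now gives
$f\leq C(|X|^{\mu_1}+|X|^{\mu_2})$. Comparing with $\ep(1+|X|^{2-n})$ and letting $\ep\to0$,
we get $f\equiv0$.
\end{proof}

\section{The positive solution of the linearized equation}

For large $R$, define
$$
m(R)=\min\{\varphi(X):X\in\Sigma,\ r=R,\ y=0\},\qquad a(R)=R^\gamma m(R).
$$
The following result is close in spirit to the growth estimates of \cite{S89}.

\begin{proposition}\label{phi}
For large $R$ we have
\begin{equation}\label{phibound}
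\varphi\leq Cm(R)(R/r)^\beta\quad\text{in }\cA_R .
\end{equation}
As $R\to\infty$, $\varphi(RX)/m(R)\to r^{-\gamma}$ smoothly on compact subsets of $\{r>0\}$.
In particular, $a(\tau R)/a(R)\to1$ for all $\tau>0$, and $a(R)=O(R^\ep)$ for all $\ep>0$.
\end{proposition}

\begin{proof}
{\it Step 1.} By the Harnack inequality there is $L\geq1$ such that $m(R')/m(R)\in[1/L,L]$ when
$R\leq R'\leq2R$ and $R$ is large. For each $\delta>0$ we also have $\varphi\leq C_\delta m(R)$ in
$\cA_R\cap\{r\geq\delta R\}$ for large $R$. Let $\eta_j=N_\varphi(2^j)/m(2^j)$. Since $\varphi\leq1$,
we have $\eta_j\leq CL^j$. Proposition~\ref{mp} with $\ep=1/(2L^2)$ gives, for large $j$,
$$
\eta_j\leq\max\Big\{C_0,\ \frac1{2L}\max(\eta_{j-1},\eta_j,\eta_{j+1})\Big\}.
$$
If $\eta_j>\max(C_0,\eta_{j-1})$ for some large $j$, then $\eta_{j+1}\geq2L\eta_j$. The same then holds
at all later steps, against $\eta_j\leq CL^j$. Hence $\eta_j$ is bounded, and \eqref{phibound} follows.

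\smallskip
{\it Step 2.} Let $\sigma=n-2-2\gamma=1+\gamma'-\gamma\geq2$. We claim that every limit
$\varphi_\infty$ of $\varphi(R_kX)/m(R_k)$ has the form
\begin{equation}\label{twomodes}
\varphi_\infty=r^{-\gamma}\big(c_1+c_2|X|^{-\sigma}\big),\qquad c_1,c_2\geq0,\quad c_1+c_2=1 .
\end{equation}
It is a positive Jacobi field on $(\cC\setminus\{0\})\times\R$, and it is $O(r^{-\beta})$ near each
point of the axis other than the origin. Let $\overline\varphi$ be its mean on the orbits of $G$, and
let $g=r^\gamma\overline\varphi$. Then
$$
g_{rr}+\frac{\sigma}{r}g_r+g_{yy}=0,\qquad g>0 ,
$$
and $D^ig=O(r^{-i-1/2})$ for $i=0,1,2$ near the same points.

Write $r=\rho\sin\vartheta$ and $y=\rho\cos\vartheta$. Let $P_k$ be the orthogonal polynomials in
$\cos\vartheta$ for the weight $\sin^\sigma\vartheta\,d\vartheta$, with $P_0=1$, and let
$g_k(\rho)=\int_0^\pi gP_k\sin^\sigma\vartheta\,d\vartheta$. Since $\sigma\geq2$, we may integrate by
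parts with no boundary terms, and we find
$$
g_k''+\frac{\sigma+1}{\rho}g_k'-\frac{k(k+\sigma)}{\rho^2}g_k=0 .
$$
Thus $g_k$ is a combination of $\rho^k$ and $\rho^{-k-\sigma}$. The positivity of $g$ gives
$|g_k|\leq C_kg_0$ for all $\rho>0$, so $g_k\equiv0$ for $k\geq1$. Hence $g=c_1+c_2\rho^{-\sigma}$
with $c_1,c_2\geq0$.

By the Harnack inequality, $|\varphi_\infty-\overline\varphi|\leq C\overline\varphi$.
Lemma~\ref{liouville}, with $\mu_1=-\gamma$ and $\mu_2=-\gamma-\sigma=2-n+\gamma$, shows that
$\varphi_\infty=\overline\varphi$. The normalization gives $c_1+c_2=1$.

\smallskip
{\it Step 3.} It remains to see that $c_2=0$. Let $\omega=2^{-\sigma}$ and
$\kappa_j=a(2^{j+1})/a(2^j)$. By \eqref{twomodes},
$$
\operatorname{dist}(\kappa_j,[\omega,1])\to0,\qquad \kappa_{j+1}-T(\kappa_j)\to0,
\qquad\text{where } T(\kappa)=1+\omega-\omega/\kappa .
$$
The map $T$ is increasing, its fixed points are $\omega$ and $1$, and $T(\kappa)>\kappa$ between them.
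Therefore $\kappa_j\to1$ or $\kappa_j\to\omega$.

Suppose that $\kappa_j\to\omega$. Then $m(R)\leq CR^{-\gamma-\sigma+1/4}=CR^{-\gamma'-3/4}$.
Recall that $\varphi$ is the Jacobian of the projection of $\Sigma$ onto $\R^n$. Using
\eqref{phibound} and \eqref{area}, and summing over dyadic $R\geq\rho/4$, we get for large $\rho$
$$
c\rho^n=\int_{\Sigma\cap\{\rho/2<r<\rho\}}\varphi
\leq C\sum_R\rho^{n-1-\beta}R^{\,\beta-\gamma'+1/4}\leq C\rho^{\,n-\gamma'-3/4}.
$$
The sum converges because $\beta-\gamma'\leq-1/2$. This is absurd. Hence $\kappa_j\to1$, so
$c_2=0$ along dyadic sequences, and therefore along all sequences.
\end{proof}

We record a consequence for the level sets of $u$. By \eqref{mse}, their mean curvature in $\R^n$ is
$$
H=\operatorname{div}\frac{\nabla u}{|\nabla u|}
=\varphi\,\nabla u\cdot\nabla(1-\varphi^2)^{-1/2}
=\frac{\nabla_\Sigma y\cdot\nabla_\Sigma\varphi}{(1-\varphi^2)^{3/2}} .
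$$
From \eqref{gradphi} and \eqref{phibound} we deduce, for large $R$,
\begin{equation}\label{H}
|H|\leq C\,a(R)R^{1/2}\,r^{-1-\beta}\qquad\text{in }\cA_R .
\end{equation}

\section{Symmetry of the solution}

We first locate the center of symmetry, and then show that the derivatives of $u$ along
rotations about it vanish. In both steps the scales are chosen with the following lemma.

\begin{lemma}\label{scales}
Let $c_j\geq0$ for $j\geq j_0$, and suppose that $\mu=\limsup j^{-1}\log_2c_j$ is finite. For every
$\ep>0$ there are arbitrarily large $j$ such that
$$
c_j\geq2^{(\mu-\ep)j}\qquad\text{and}\qquad
c_{j+i}\leq2^{\mu i+\ep|i|}c_j\quad\text{for all }i\geq j_0-j .
$$
\end{lemma}

\begin{proof}
Let $d_j=2^{-\mu j}c_j$. Take a large $l$ with $d_l\geq2^{-\ep l/2}$, and let $j$ maximize
$d_j2^{-\ep|j-l|}$. The second inequality follows from the triangle inequality. Moreover,
$d_j\geq2^{\ep|j-l|-\ep l/2}\geq2^{-\ep j/2}$. This gives the first inequality, and it also shows that
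$j\to\infty$ as $l\to\infty$.
\end{proof}

The next proof is the integrability argument of Allard and Almgren \cite{AA}, applied to a level set
that is only approximately minimal. We set $\mu_0=(1-\gamma)/2$, so that $1-\gamma<\mu_0<0$.

\begin{lemma}\label{center}
After a translation of $\R^n$, the set $S=\{u=0\}$ satisfies
$\operatorname{dist}(x,\cC)\leq C|x|^{\mu_0}$ for all large $x\in S$.
\end{lemma}

\begin{proof}
For large $j$, the part $S_j$ of $S$ in $\{2^{j-1}\leq r\leq2^{j+1}\}$ is, after rescaling, smoothly
close to a rotation of $\cC$. Among the rigid copies of $\cC$ with vertex in $B_{2^{j}/10}$, let
$\cC_j$ minimize
$$
D_j=\sup_{x\in S_j}\operatorname{dist}(x,\cC_j).
$$
Then $D_j=o(2^j)$. The rigid copies of $\cC$ form a finite-dimensional manifold with tangent space
$\cK$, and no nonzero element of $\cK$ vanishes on an annulus. Since $S_j$ and $S_{j+1}$ overlap,
one passes from $\cC_j$ to $\cC_{j+1}$ by moving the vertex and rotating about it, by amounts at most
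\begin{equation}\label{moves}
C(D_j+D_{j+1})\qquad\text{and}\qquad C2^{-j}(D_j+D_{j+1}),
\end{equation}
respectively.

Let $\mu=\limsup j^{-1}\log_2D_j\leq1$. We claim that $\mu\leq1-\gamma$. Suppose not. Choose $\ep>0$
so that $\mu-2\ep>1-\gamma$, and so that $0$ and $1$ are the only degrees of homogeneous Jacobi fields of
$\cC$ in $(-\gamma,1+\ep]$. Let $j=j_k\to\infty$ be given by Lemma~\ref{scales}, and let $R_k=2^{j_k}$.
Write $S$ as the normal graph of a function $f_k$ over large annuli of $\cC_{j_k}$, and consider
$f_k(R_k\,\cdot)/D_{j_k}$.

By \eqref{moves}, these functions are locally bounded. They solve linear equations whose
coefficients tend to those of the Jacobi operator of $\cC$. By \eqref{H}, the right hand sides are
locally bounded by $CR_k^{1-\gamma+\ep}/D_{j_k}$, which tends to zero. Hence a subsequence converges in
$C^1_{\rm loc}$ to a Jacobi field $f$ on $\cC\setminus\{0\}$. Using \eqref{moves} again,
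$$
\inf_{k\in\cK}\ \sup_{2^{i-1}\leq r\leq2^{i+1}}|f-k|\leq2^{\mu i+\ep|i|}
\qquad\text{for all }i\in\mathbb Z .
$$
Expand $f$ in eigenfunctions of $\Lambda$ and let $i\to\pm\infty$. Each homogeneous term of $f$ not in
$\cK$ must have degree in $[\mu-\ep,\mu+\ep]$, and there are no such terms. So $f\in\cK$. But then moving
$\cC_{j_k}$ by the corresponding rigid motion would reduce $D_{j_k}$ to $o(D_{j_k})$, against its
minimality. This proves the claim.

Thus $D_j\leq C2^{\mu_0j}$. Summing \eqref{moves}, we see that $\cC_j$ converges to a rigid copy
$\cC_\infty$ of $\cC$, and that $\operatorname{dist}(x,\cC_\infty)\leq C|x|^{\mu_0}$ on $S$. Since
$\cO\times\R$ is a blow-down of $u$, the cone $\cC_\infty$ is a translate of $\cC$.
\end{proof}

From now on we use the translated coordinates, in which sections 2 and 3 apply equally.
The blow-down is now unique, as was shown in \cite{S89}, and no further rotations are needed.

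\begin{proof}[Proof of Proposition~\ref{sym}]
Let $K$ belong to the Lie algebra of $G$, and consider the Jacobi field
$$
\psi=Kx\cdot\nu=-\varphi\,Kx\cdot\nabla u ,\qquad |\psi|\leq C|X|.
$$
We must show that $\psi\equiv0$.

For each $\delta>0$, the part of $\Sigma$ in $\{r\geq\delta|X|\}$ is, far from the origin, the normal graph
of a function $h$ over $\cC\times\R$. By Proposition~\ref{phi}, we have
$|h_y|\leq C\varphi\leq C_\delta|X|^{\mu_0-1}$ there. Together with Lemma~\ref{center}, this gives
$|h|\leq C_\delta|X|^{\mu_0}$, and by interior estimates $|\nabla h|\leq C_\delta|X|^{\mu_0-1}$.
Since $K$ preserves $\cC$ and its normal,
$$
\psi=\pm(1+o(1))\,Kh ,
$$
where $Kh$ is the derivative of $h$ along the rotation. Note that $Kh$ has zero mean on each orbit of $G$,
and that
\begin{equation}\label{psireg}
|\psi|\leq C_\delta|X|^{\mu_0}\qquad\text{in }\{r\geq\delta|X|\}.
\end{equation}

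Let $\mu=\limsup j^{-1}\log_2N_\psi(2^j)\leq1$. We claim that $\mu<-(n-2)/2$. Suppose not, fix
$0<\ep<|\mu_0|/2$, and let $R_k=2^{j_k}$ be given by Lemma~\ref{scales}. Then $N_\psi(R_k/2)$ and
$N_\psi(2R_k)$ are at most $CN_\psi(R_k)$. By Proposition~\ref{mp}, there is $\delta>0$ such that the
supremum defining $N_\psi(R_k)$ is achieved in $\{r\geq\delta R_k\}$.

This has two consequences. First, by \eqref{psireg},
$R_k^{\mu-\ep}\leq N_\psi(R_k)\leq CR_k^{\mu_0}$, and so $\mu+\ep<0$. Second, a subsequence of
$\psi(R_kX)/N_\psi(R_k)$ converges to a nonzero Jacobi field $\psi_\infty$ on
$(\cC\setminus\{0\})\times\R$. It has zero mean on the orbits of $G$, and
$$
|\psi_\infty|\leq C(|X|/r)^\beta\big(|X|^{\mu-\ep}+|X|^{\mu+\ep}\big).
$$
Since $2-n<\mu-\ep<\mu+\ep<0$, this contradicts Lemma~\ref{liouville}. The claim is proved.

We have $2\beta\leq5<n-1$. Thus \eqref{area} gives, for dyadic $R\to\infty$,
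$$
\int_{\cA_R}\psi^2\leq CN_\psi(R)^2R^n=o(R^2).
$$
We conclude as in Berestycki, Caffarelli, and Nirenberg \cite{BCN}. The quotient $w=\psi/\varphi$ solves
$\operatorname{div}_\Sigma(\varphi^2\nabla w)=0$. Multiply by $w\chi^2$, where $\chi$ is a standard cutoff
between $B_R$ and $B_{2R}$, to get
$$
\int_\Sigma\varphi^2|\nabla w|^2\chi^2\leq4\int_\Sigma\psi^2|\nabla\chi|^2\longrightarrow0 .
$$
Hence $w=-Kx\cdot\nabla u$ is constant. It vanishes at $x=0$, so $\psi\equiv0$. Thus $u$ is
$G$-invariant, that is, doubly radial.
\end{proof}

\section{Asymptotics of doubly radial solutions}

In this section $u=u(s,t)$, and we work in the quadrant $Q=\{s\geq0,\ t\geq0\}$, with polar
coordinates $(r,\theta)$. Note that $cr\leq\xi\leq r$ in $Q$. In each region $\{r\geq\delta|X|\}$, far from
the origin, $E$ is given by $z>h(\xi,y)$, where $h/\xi\to0$ and $\nabla h\to0$ at infinity.

We label the leaves by a function $b$. It equals $0$ on $\cC$ and $\pm\lambda^{1+\gamma}$ on
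$\lambda\cL_\pm$. By (A), $b$ is of class $C^1$ and homogeneous of degree $1+\gamma$, its gradient does not
vanish outside the origin, and
\begin{equation}\label{bexp}
b=z\,\xi^\gamma(1+o(1))\qquad\text{as }z/\xi\to0 .
\end{equation}
By Lemma~\ref{blowup},
\begin{equation}\label{normals}
|\nabla u|\to\infty\quad\text{and}\quad
\frac{\nabla u}{|\nabla u|}-\frac{\nabla b}{|\nabla b|}\to0\qquad\text{as }|x|\to\infty .
\end{equation}

\begin{lemma}\label{outer}
As $R\to\infty$,
$$
\frac{h(R\xi,Ry)}{a(R)R^{1-\gamma}}\longrightarrow y\,\xi^{-\gamma}
\qquad\text{in }C^1_{\rm loc}(\{\xi>0\}).
$$
\end{lemma}

\begin{proof}
Since $\varphi=h_y/\sqrt{1+|\nabla h|^2}$, Proposition~\ref{phi} gives
\begin{equation}\label{hy}
h_y(R\xi,Ry)/m(R)\to\xi^{-\gamma}\qquad\text{in }C^1_{\rm loc}(\{\xi>0\}).
\end{equation}
It is therefore enough to prove that $f(\xi)=h(\xi,0)$ satisfies $|f|+\xi|f'|=o(W)$, where
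$W(\xi)=\xi\,h_y(\xi,0)$. By \eqref{hy}, we have $\xi W'/W\to1-\gamma$.

The minimal surface equation for $h$ is
$$
\sum_{i,j}\Big(\delta_{ij}-\frac{h_ih_j}{1+|\nabla h|^2}\Big)h_{ij}
=(\partial_z-h_\xi\partial_\xi)\log(s^{p-1}t^{q-1})\Big|_{z=h}.
$$
On $\{z=0\}$, the function $\log(s^{p-1}t^{q-1})$ has $\xi$-derivative $(n-2)/\xi$, and its first two
$z$-derivatives are $0$ and $-(n-2)/\xi^2$. On $\{y=0\}$, \eqref{hy} gives $h_{yy}=o(W/\xi^2)$ and
$h_{\xi y}=O(W/\xi^2)$. Hence
$$
\xi^2f''+(n-2+o(1))\,\xi f'+(n-2+o(1))f=o(W).
$$
The vector $V=(f,\xi f')/W$ thus solves $\xi V'=(B+o(1))V+o(1)$, where $B$ is a constant matrix with
eigenvalues $-1$ and $-1-(\gamma'-\gamma)$. Both are negative, so $V\to0$.
\end{proof}

We now carry this information into the narrow region.

\begin{lemma}\label{inner}
For large $R$, the set $\{u=R\}\cap\{\xi\leq R\}\subset Q$ is a simple arc. It joins the $s$-axis to the
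point $(\xi,z)=(R,h(R,R))$, and meets the axes only at its first endpoint. Along it,
$$
b=(1+o(1))\,a(R)R\qquad\text{uniformly as }R\to\infty .
$$
The same holds for $\{u=-R\}$, with the $t$-axis, the point $(R,h(R,-R))$, and $b=-(1+o(1))a(R)R$.
\end{lemma}

\begin{proof}
We treat $\{u=R\}$; the other case is identical. For each $\delta>0$, its part in
$\{r\geq\delta R,\ \xi\leq R\}$ is a single arc on which $b=(1+o(1))a(R)R$, by Lemma~\ref{outer} and \eqref{bexp}.

Write $\nabla u/|\nabla u|=(\sin\alpha,-\cos\alpha)$ and $\nabla b/|\nabla b|=(\sin\alpha_0,-\cos\alpha_0)$.
By (A), $\alpha_0=\alpha_0(\theta)$ belongs to $C^1([0,\pi/2])$, and
$$
\alpha_0(0)=\pi/2,\qquad\alpha_0(\pi/2)=0,\qquad\alpha_0(\theta_0)=\theta_0,\qquad\alpha_0'(\theta_0)=-\gamma .
$$
Moreover, $\sin(\alpha_0-\theta)$ has the sign of $\theta_0-\theta$ and vanishes only at $\theta_0$.
Let $e=\alpha-\alpha_0(\theta)$. By \eqref{normals}, $e\to0$ uniformly on $\{u=R\}$ as $R\to\infty$.
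On the axes we have $e=0$, by symmetry.

Parametrize the level curve by arc length $\tau$, with velocity $(\cos\alpha,\sin\alpha)$. Then
$\dot r=\cos(\alpha-\theta)$ and $r\dot\theta=\sin(\alpha-\theta)$. The formula for the mean curvature of a
doubly radial hypersurface gives
$$
r\dot e=\Phi(\theta,\alpha)\pm rH,
$$
where
$$
\Phi(\theta,\alpha)=(q-1)\frac{\cos\alpha}{\sin\theta}-(p-1)\frac{\sin\alpha}{\cos\theta}
-\alpha_0'(\theta)\sin(\alpha-\theta).
$$
The leaves are minimal, so $\Phi(\theta,\alpha_0(\theta))=0$. Hence $r\dot e=-\kappa e\pm rH$, where $\kappa$
is a mean value of
$$
-\partial_\alpha\Phi=(q-1)\frac{\sin\alpha}{\sin\theta}+(p-1)\frac{\cos\alpha}{\cos\theta}
+\alpha_0'(\theta)\cos(\alpha-\theta).
$$
For small $e$, this quantity is bounded below. At $\theta=\alpha=\theta_0$ it equals
$n-2-\gamma=\gamma'+1\geq\beta+3/2$. We may thus fix a sector $\mathcal S=\{|\theta-\theta_0|\leq\eta\}$ in which,
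for large $R$, we have $\kappa\geq\beta+1$ and $\dot r\geq1/2$. Outside $\mathcal S$, the angle $\theta$ moves
towards $\theta_0$ with $r|\dot\theta|\geq c>0$.

Take a point of $\{u=R\}$ with $r\leq\delta R$, where $\delta$ is small, and follow the curve backwards.
It cannot remain in $\mathcal S$, since it stays away from the origin. Once outside $\mathcal S$, it reaches an
axis after an interval on which $\int d\tau/r\leq C$. Followed forwards, the curve enters $\mathcal S$ and stays
there, with $r$ increasing, until it joins the arc described in the first paragraph. Hence
$\{u=R\}\cap\{\xi\leq R\}$ is a single arc that starts on an axis.

Let $M=a(R)R^{1/2}$. By \eqref{H}, $r^{1+\beta}|H|\leq CM$ on the arc. The function $Y=r^\beta|e|$ vanishes at
the starting point and satisfies, almost everywhere,
$$
r\dot Y\leq C(Y+M)\ \text{ outside }\mathcal S,\qquad r\dot Y\leq-Y+CM\ \text{ in }\mathcal S .
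$$
Therefore $Y\leq CM$. It follows that
$$
|\dot b|=|\nabla b|\,|\sin e|\leq Cr^\gamma|e|\leq CMr^{-1/2}.
$$
So the oscillation of $b$ on the part of the arc that precedes $r=\delta R$ is at most
$CM(\delta R)^{1/2}=C\delta^{1/2}a(R)R$, with $C$ independent of $\delta$. Letting $R\to\infty$ and then
$\delta\to0$, we obtain $b=(1+o(1))a(R)R$ on the whole arc. In particular $b>0$ on it, and thus it starts on
the $s$-axis.
\end{proof}

\section{Uniqueness of the entire graph}

Let $u$ and $v$ be doubly radial solutions with blow-down $\cO\times\R$. We write $a_u,h_u$ and $a_v,h_v$ for
the corresponding functions. If $v_\lambda(x)=\lambda^{-1}v(\lambda x)$ and $c\in\R$, Proposition~\ref{phi} gives
\begin{equation}\label{scaling}
a_{v+c}(R)/a_v(R)\to1\qquad\text{and}\qquad a_{v_\lambda}(R)/a_v(R)\to\lambda^{-\gamma}.
\end{equation}
The difference $v-u$ solves a linear elliptic equation with no zeroth order term, and hence obeys the
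maximum principle in bounded domains.

\begin{lemma}\label{monotone}
If $\limsup_{R\to\infty}a_u(R)/a_v(R)>1$, then $v(s,0)-u(s,0)$ is nondecreasing in $s\geq0$.
\end{lemma}

\begin{proof}
Let $w=v-u$, and suppose that $w(s_1,0)>w(s_2,0)$ for some $0\leq s_1<s_2$. By \eqref{scaling}, we may add a
constant to $v$ and assume that
$$
w(s_1,0)>0>w(s_2,0).
$$
Fix $\eta>0$ and take a very large $R$ with $a_u(R)\geq(1+\eta)a_v(R)$. Let $\Gamma\subset Q$ be the simple arc,
from the $s$-axis to the $t$-axis, formed by the three pieces
$$
\{u=R,\ \xi\leq R\},\qquad\{\xi=R,\ |u|\leq R\},\qquad\{u=-R,\ \xi\leq R\}.
$$
It leaves every compact set as $R\to\infty$. Together with the axes, it bounds a closed topological disc
$\Omega$ whose boundary contains $(s_1,0)$ and $(s_2,0)$.

We claim that along $\Gamma$ the function $w$ is first positive and then negative, with a single zero.
The middle piece consists of the points $(\xi,z)=(R,h_u(R,y))$ with $|y|\leq R$. At such a point $u=y$, and $w$
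has the sign of $h_u(R,y)-h_v(R,y)$. By Lemma~\ref{outer}, this difference is strictly increasing in $y$,
positive at $y=R$, and negative at $y=-R$.

On the first piece, Lemma~\ref{inner} gives $b=(1+o(1))a_u(R)R$, whereas $b=(1+o(1))a_v(R)R$ on
$\{v=R,\ \xi\leq R\}$. So these two arcs are disjoint, and $w$ does not vanish on the first piece. It is positive
at one endpoint, and hence on the whole piece. In the same way $w<0$ on the third piece. The claim follows.

Apply the maximum principle in the subset of $\R^n$ that corresponds to $\Omega$. It shows that every component of
$\Omega\cap\{w>0\}$, and every component of $\Omega\cap\{w<0\}$, meets $\Gamma$. Thus there is a path in
$\Omega\cap\{w>0\}$ from $(s_1,0)$ to a point $P_+\in\Gamma$, and a path in $\Omega\cap\{w<0\}$ from $(s_2,0)$ to a
point $P_-\in\Gamma$. By the claim, the points $(s_1,0)$, $(s_2,0)$, $P_+$, $P_-$ appear in this order on
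$\partial\Omega$. The two paths must therefore cross, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{sym}, after translating each solution we may assume that $u$ and $v$ are doubly radial.
Consider the closed subsets of $(0,\infty)$
$$
I_\pm=\big\{\lambda>0:\ \pm\big(v_s(\lambda s,0)-u_s(s,0)\big)\geq0\ \text{ for all }s\geq0\big\}.
$$
By \eqref{scaling}, the ratio $a_u/a_{v_\lambda}$ tends to $1$ for at most one value of $\lambda$. For every other
value, Lemma~\ref{monotone} applies to $(u,v_\lambda)$ or to $(v_\lambda,u)$, and so $\lambda\in I_+\cup I_-$.
Since this union is closed, it is all of $(0,\infty)$.

By \eqref{normals}, both $u_s(s,0)$ and $v_s(s,0)$ tend to $+\infty$ as $s\to\infty$. Fix $s_0$ with
$u_s(s_0,0)>0$. Since $v_s(0,0)=0$, small values of $\lambda$ do not belong to $I_+$, while large values do not
belong to $I_-$. Thus both sets are nonempty, and by connectedness there is $\lambda\in I_+\cap I_-$.
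For this $\lambda$ and some constant $c$, the function $w=u-v_\lambda-c$ vanishes on $\{t=0\}$.

Suppose that $w\not\equiv0$. It is real analytic, so let $P$ be the first nonzero homogeneous term of its Taylor
series at the origin. Since $\nabla u(0)=\nabla v_\lambda(0)=0$, the polynomial $P$ is harmonic. It is also doubly
radial and vanishes on $\{t=0\}$. Hence $P=\sum_{j\geq j_0}P_j(s)t^{2j}$, with $j_0\geq1$ and $P_{j_0}\neq0$.
The coefficient of $t^{2j_0-2}$ in $\Delta P$ is then $2j_0(2j_0+q-2)P_{j_0}\neq0$, a contradiction.
Therefore $u=v_\lambda+c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If \eqref{range} holds, a nonconstant doubly radial solution exists by Theorem~\ref{exist} and
Proposition~\ref{sym}.

Conversely, let $u$ be any such solution. It is not affine, so it has a blow-down $F\times\R$, where $F$ is a
nontrivial $G$-invariant minimizing cone. The only ray in the interior of $Q$ that generates a hypersurface of zero
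mean curvature is $\{\theta=\theta_0\}$. Hence $F$ is $\cO$ or its complement. Thus \eqref{range} holds, and either
$u$ or $-u$ has blow-down $\cO\times\R$. The previous proof, in which no translation is now needed, gives the
conclusion.
\end{proof}

\end{document}
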